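# Uniqueness and non-uniqueness for inhomogeneous viscous fluid flows in polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniqueness for the two-dimensional incompressible Navier–Stokes equations with variable density and no-slip walls. In smooth domains, regular data and a force in $L^q$, $q>2$, determine a unique solution. We prove that this statement holds in a polygon if and only if the polygon is convex. In every non-convex polygon we construct two strong solutions that start from rest with the same smooth positive density and the same force. When all angles are at most $5\pi/4$, we find the exact threshold: uniqueness holds if and only if $q\ge 2(5-\lambda^2)/(1+4\lambda-\lambda^2)$, where $\lambda$ is the smallest corner exponent of the Stokes problem. The positive part of this result covers flows whose velocity gradient is unbounded.

**Contents.** 1. Introduction. 2. Preparations. 3. Amplification by a horseshoe. 4. On stirring flows near a corner. 5. On the passage from one scale to the next. 6. A proof of Theorem 1. 7. A proof of Theorem 3.

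## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a polygon, that is, a bounded Lipschitz domain whose boundary consists of finitely many segments. An incompressible viscous fluid with density $\rho$ and velocity $u$ in $\Omega$ obeys

$$
\left\{\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=0,\qquad \operatorname{div}u=0&&\text{in }(0,T)\times\Omega,\\
&\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla\pi=\rho f&&\text{in }(0,T)\times\Omega,\\
&u|_{\partial\Omega}=0,\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{aligned}\right.\tag{1.1}
$$

Let $A$ be the Stokes operator in $L^2_\sigma(\Omega)$. For an interval $I$ set
$$\mathbb E(I)=H^1(I;L^2_\sigma)\cap L^2(I;D(A)).$$
A *strong solution* is a distributional solution with $\rho\in L^\infty$ and $u\in\mathbb E(0,T)$.

For constant density, solutions are unique in every planar domain [17]. For variable density in a smooth domain, Ladyzhenskaya and Solonnikov [18] proved unique solvability for regular data, positive density and $f\in L^q((0,T)\times\Omega)$, with any $q>2$. Their argument uses the bound
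$$\nabla u\in L^1(0,T;L^\infty(\Omega)),\tag{1.2}$$
which fails at a re-entrant corner. The question treated here is whether uniqueness survives this failure.

For an angle $\omega\in(\pi,2\pi)$, let $\lambda=\lambda(\omega)\in(1/2,\pi/\omega)$ be the root of $\sin(\lambda\omega)=\lambda|\sin\omega|$. Define
$$q_*(\omega)=\frac{2(5-\lambda^2)}{1+4\lambda-\lambda^2},\qquad\text{so that}\qquad 1-\frac2{q_*}=\frac{4(1-\lambda)}{5-\lambda^2}.$$
Then $q_*\to2$ as $\omega\to\pi$, and $q_*(5\pi/4)\approx2.81$.

### 1.1. Non-uniqueness in non-convex polygons

**Theorem 1.** *Suppose that $\Omega$ has a vertex with angle $\omega\in(\pi,2\pi)$. There are $q>2$ and $\rho_0\in C^\infty(\overline\Omega)$, $\rho_0\ge1$, with the following property. For every $T>0$ there is $f\in C^\infty([0,T];L^q(\Omega))$ such that (1.1) with $u_0=0$ has two strong solutions, whose densities and velocities differ on every interval $(0,t)$.*

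*If $\omega\le5\pi/4$, any $q\in(2,q_*(\omega))$ can be prescribed.*

**Remark 2.** The force is $C^\infty$ in $(t,x)$ away from the vertex, and both $\rho_0-1$ and $f$ can be taken arbitrarily small. Strong solutions satisfy the energy equality, so finite energy weak solutions are non-unique as well.

### 1.2. Uniqueness and the sharp exponent

**Theorem 3.** *Suppose that all angles of $\Omega$ are at most $5\pi/4$. Let $q>2$, and assume $q\ge q_*(\omega)$ for every re-entrant angle $\omega$. Let $\rho_0$ be Lipschitz and positive on $\overline\Omega$, let $u_0\in D(A)$, and let $f\in L^2(0,T;L^q(\Omega))$. Then (1.1) has at most one strong solution.*

Say that $(U_q)$ holds if strong solutions are unique for all $\rho_0,u_0,f$ in the classes of Theorem 3. The two theorems give at once:

**Corollary 4.**

1. *A polygon satisfies $(U_q)$ for all $q>2$ if and only if it is convex.*
2. *A non-convex polygon with angles at most $5\pi/4$ satisfies $(U_q)$ if and only if $q\ge q_*(\omega)$ for each of its re-entrant angles.*

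**Remark 5.** Theorem 3 includes unforced flows and flows under gravity. Theorem 1 needs a force. The exact threshold for angles above $5\pi/4$ is not determined here.

### 1.3. Short history

Global weak solutions were constructed by Kazhikhov, by Simon [22] in Lipschitz domains, and by Lions [20], who left their uniqueness open even in dimension two. Danchin and Mucha [6] used Lagrangian coordinates and (1.2) to obtain uniqueness for merely bounded densities. The energy class was reached by Hao, Shao, Wei and Zhang [14] and Škondrić [23] in the plane, and by Wang [25] in bounded domains.

These works concern the plane, the torus or regular boundaries. They rely on (1.2) or a time-weighted version of it, and the difficulty of doing without that bound is pointed out in [1]. Li [19] proved non-uniqueness in a much weaker three-dimensional class, with densities in $L^p$ for $p$ near $1$. Non-convex polygons are a standard setting in numerical analysis, see for example [8]. To our knowledge, neither uniqueness nor its failure had been established there.

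### 1.4. Why does a corner matter?

A re-entrant corner carries a Stokes flow $V$ of size $|x|^\lambda$. A small multiple of $V$ stretches fluid near the vertex very quickly. Combined with weak local shears, it produces a rapidly iterated horseshoe map.

We place small density bumps at scales $r_k\to0$. If two solutions disagree on bump $k+1$, a force that is hydrostatic for one of them sets the other in motion. We mix bump $k$, let this motion displace it, and unmix it. The solutions then disagree on bump $k$. For $q\ge q_*$ the force is too regular to do this, and the flow map can be controlled in a frame that commutes with $V$.

Several ingredients come from elsewhere. Absorbing the residual of a prescribed flow into the force is as in Vishik [24] and Albritton–Brué–Colombo [2]. Stages accumulating at $t=0$ appear in Depauw [9]. Stirring by alternating flows goes back to Aref [3], and the cone argument is classical [21]. Commuting the flow with adapted vector fields follows Chemin [5].

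## 2. Preparations

### 2.1. Notation

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\mathbb P$ for the Helmholtz projection, and $B(a)$ for the disc of radius $a$ about $0$. Also
$$\nabla^\perp=(-\partial_2,\partial_1),\qquad a\wedge b=a_1b_2-a_2b_1,\qquad [a,b]=a\cdot\nabla b-b\cdot\nabla a.$$
The symbols $\lesssim$ and $\approx$ denote bounds up to constants. With
$$\|w\|_{\mathbb E(I)}=\|\partial_tw\|_{L^2L^2}+\|Aw\|_{L^2L^2}+\sup_I\|\nabla w\|_2,$$
the spectral theorem gives, uniformly in $I=(t_0,t_1)$,
$$\|w\|_{\mathbb E(I)}\lesssim\|\nabla w(t_0)\|_2+\|\partial_tw+Aw\|_{L^2L^2}.\tag{2.1}$$

A vertex under discussion is placed at $0$, so that $\Omega$ coincides in $B(4R_0)$ with $\Sigma=\{|\theta|<\omega/2\}$. Here $(R,\theta)$ are polar coordinates. We put $d=\operatorname{dist}(x,\partial\Sigma)$.

### 2.2. The Stokes problem near a vertex

The corner exponents are the roots $z$ of
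$$\sin^2(z\omega)=z^2\sin^2\omega.\tag{2.2}$$

**Lemma 6.**

1. *Equation (2.2) has exactly one root in $0<\operatorname{Re}z\le\pi/\omega$, and it is simple. It equals $1$ if $\omega<\pi$, and $\lambda\in(1/2,\pi/\omega)$ if $\omega>\pi$.*
2. *If $\pi<\omega\le5\pi/4$, then $\lambda>2/3$, and the only roots in $0<\operatorname{Re}z\le13/10$ are the simple roots $\lambda$ and $1$.*

*Proof.* Put $\omega z=s+it$ and $h(s)=|\sin s|/s$. The equation reads $\sin(s+it)=\pm h(\omega)(s+it)$. If $t\ne0$, its real and imaginary parts give
$$\frac{\tan s}{s}=\frac{\tanh t}{t}\in(0,1),\qquad|\cos s|<h(\omega).$$
The first relation is impossible for $0<s\le\pi$. On this interval $h$ decreases strictly from $1$ to $0$, and $h(\omega/2)>h(\omega)$. This proves (1).

On $[\pi,2\pi]$, the function $h$ increases up to a point beyond $5\pi/4$ and then decreases. In case (2), therefore, $h(\omega)\le h(5\pi/4)<0.1801$. A non-real root with $\pi<s<2\pi$ would satisfy $0<\tan s<s<3\pi/2$, hence $|\cos s|>0.2$, which is impossible. Finally, $h(5\pi/6)>0.19$ and $h(13\pi/8)>0.1809$. This proves (2). ∎

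Let $\omega>\pi$. Define
$$\psi=cR^{1+\lambda}\cos((1-\lambda)\theta)\,\big(g(\theta)-g(\omega/2)\big),\qquad g(\theta)=\frac{\cos((1+\lambda)\theta)}{\cos((1-\lambda)\theta)},$$
with $c$ chosen so that $\psi(1,0)=1$. This function is biharmonic, and
$$g'(\theta)=-\frac{\sin2\lambda\theta+\lambda\sin2\theta}{\cos^2((1-\lambda)\theta)}.$$
The numerator vanishes at $0$ and $\omega/2$. Its derivative $4\lambda\cos((1+\lambda)\theta)\cos((1-\lambda)\theta)$ changes sign once in between and is negative at $\omega/2$. Thus $\psi>0$ in $\Sigma$, with zeros of order exactly two on the walls.

The field $V=\nabla^\perp\psi$ solves the homogeneous Stokes problem in $\Sigma$. Homogeneity gives
$$\psi\approx d^2R^{\lambda-1},\quad|V|\approx dR^{\lambda-1},\quad V_\theta\approx d^2R^{\lambda-2},\quad|\nabla V|\lesssim R^{\lambda-1},\quad|V\cdot\nabla V|\lesssim\frac{|V|^2}{R}.\tag{2.3}$$
Let $U=\nabla^\perp(\chi\psi)$, where $\chi\in C_c^\infty(B(3R_0))$ equals $1$ on $B(2R_0)$. Then $U\in D(A)$ and $AU=\mathbb Pg_U$, with $g_U$ smooth and zero in $B(2R_0)$. The field $U\cdot\nabla U$ is bounded because $\lambda>1/2$.

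We use the classical corner decomposition; see [16], [13, §7.3], [15] and [7].

**Proposition 7.** *Let $1<p<\infty$, and let $v\in H^1_{0,\sigma}(\Omega)$ solve $-\Delta v+\nabla\pi=g\in L^p$, with $\int\pi=0$. Away from the vertices, $(v,\pi)\in W^{2,p}\times W^{1,p}$.*

*At a given vertex, suppose that the roots of (2.2) in $0<\operatorname{Re}z\le2-2/p$ are simple, and that no root other than $1$ has real part $2-2/p$. Near that vertex, $(v,\pi)$ is the sum of a pair in $W^{2,p}\times W^{1,p}$ and a combination of homogeneous Stokes solutions of degrees $(z,z-1)$, one for each root $z\ne1$ in the strip. The coefficients and the norms of the regular parts are bounded by $C\|g\|_p$.*

Taking $p=4/3$ gives, for $v\in D(A)$ and its pressure,
$$\|v\|_{C(\overline\Omega)}+\|\nabla v\|_4+\|\pi\|_4\lesssim\|Av\|_2.\tag{2.4}$$
At a re-entrant vertex set $\lambda^*=1$ if $\omega\le5\pi/4$, and $\lambda^*=\pi/\omega$ otherwise. For $\alpha\in(\lambda,\lambda^*)$ take $2-2/p=\alpha$. Since $W^{2,p}\subset C^\alpha$, we obtain a bounded linear functional $\kappa$ on $D(A)$, with $\kappa(U)=1$, such that
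$$|v(x)-\kappa(v)V(x)|\lesssim d^\alpha\|Av\|_2\qquad(|x|\le R_0).\tag{2.5}$$

The next lemma straightens $V$. Write $\langle Q\rangle=1+|Q|$.

**Lemma 8.** *There is a diffeomorphism $\Gamma:\mathbb R\times(0,\infty)\to\Sigma$ such that*
$$\psi(\Gamma(Q,P))=P,\quad\partial_Q\Gamma=V,\quad P\partial_P\Gamma=\frac{\Gamma-(1-\lambda)QV}{1+\lambda},\quad\det D\Gamma=-1.$$
*For $1/2\le P\le2$ and $i+j\le2$,*
$$|\Gamma|\approx\langle Q\rangle^{\frac2{3-\lambda}},\qquad d(\Gamma)\approx\langle Q\rangle^{\frac{1-\lambda}{3-\lambda}},\qquad|\partial_Q^i\partial_P^j\Gamma|\lesssim\langle Q\rangle^{\frac2{3-\lambda}-i}.$$
*Moreover $|\partial_P\Gamma(S,1)|\approx S^{2/(3-\lambda)}$ for large $S$.*

*Proof.* Let $\Gamma(\cdot,1)$ be the orbit of $V$ through $(1,0)$. On $\{\psi=1\}$ the field $V$ is bounded and $V_\theta>0$, so the orbit is complete and traverses this whole curve. Set
$$\Gamma(Q,P)=P^{\frac1{1+\lambda}}\,\Gamma\big(P^{-\frac{1-\lambda}{1+\lambda}}Q,1\big).$$
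The four identities follow by homogeneity and differentiation.

Since $\psi$ has double zeros on the walls, the orbit satisfies $|dR/dQ|=(c+o(1))R^{(\lambda-1)/2}$ as $|Q|\to\infty$, with $c>0$. Hence $R\approx\langle Q\rangle^{2/(3-\lambda)}$ and $QR'/R\to2/(3-\lambda)$. The bounds now follow from (2.3). The radial component of $\partial_P\Gamma(S,1)$ is $(1/(3-\lambda)+o(1))R$, which gives the last claim. ∎

In these coordinates, a field $\nabla^\perp\Psi$ acts by $\dot Q=\partial_P\Psi$, $\dot P=-\partial_Q\Psi$.

### 2.3. Transport and a perturbed system

Let $u\in L^1(I;H^1_{0,\sigma})$. By DiPerna–Lions [10], the transport equation with bounded data has a unique bounded solution. It is constant along a measure-preserving flow, almost all of whose trajectories are integral curves of $u$. If such fields converge in $L^1L^2$ to another such field, and uniformly bounded data converge in $L^2$, then the solutions converge in $C(\overline I;L^2)$.

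Given $\bar u\in\mathbb E(I)$ and $h$, consider
$$\partial_t\rho+u\cdot\nabla\rho=0,\qquad \mathbb P\big[\rho(\partial_tw+u\cdot\nabla w+w\cdot\nabla\bar u-h)\big]+Aw=0,\qquad u=\bar u+w.\tag{2.6}$$

**Lemma 9.** *There is $\varepsilon_0=\varepsilon_0(\Omega)>0$ with the following property. Let $I=(t_0,t_1)$ be bounded, and suppose that $1\le\rho(t_0)\le1+\varepsilon_0$ and*
$$\sup_I(\|\bar u\|_\infty+\|\nabla\bar u\|_2)\le\varepsilon_0,\qquad\delta:=\|\nabla w(t_0)\|_2+\|h\|_{L^2L^2}\le\varepsilon_0.$$
*Then (2.6) has a solution with $\|w\|_{\mathbb E(I)}\lesssim\delta$.*

*Proof.* Given $\tilde w$ with $\|\tilde w\|_{\mathbb E}\le C\delta$, transport $\rho$ by $\bar u+\tilde w$ and solve
$$\partial_tw+Aw=\mathbb P\big[(1-\rho)\partial_t\tilde w-\rho((\bar u+\tilde w)\cdot\nabla\tilde w+\tilde w\cdot\nabla\bar u-h)\big].$$
By (2.1) and (2.4), $\|w\|_{\mathbb E}\lesssim\delta+\varepsilon_0\|\tilde w\|_{\mathbb E}+\|\tilde w\|_{\mathbb E}^2$. The ball is therefore preserved for suitable $C$ and $\varepsilon_0$. The map is weakly sequentially continuous, by the Aubin–Lions lemma and the stability of transport. The Schauder–Tychonoff theorem gives a fixed point. ∎

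## 3. Amplification by a horseshoe

For the variable $\xi\in\mathbb R^2$ we use the maximum norm, and we put $\mathcal C_a=[-a,a]^2$. For $\Lambda\ge100$ let
$$F_\Lambda(\xi)=(4\sin\Lambda\xi_1-\xi_2,\ \xi_1).$$

**Definition 10.** A *$\Lambda$-map* is an area-preserving diffeomorphism $\Phi$ between open sets containing $\mathcal C_3$, such that $\Phi^{\pm1}-F_\Lambda^{\pm1}$ and their first partial derivatives are bounded by $1/100$ on $\mathcal C_3$.

**Proposition 11.** *Let $\Phi$ be a $\Lambda$-map and let $E_N=\{\xi:\Phi^j(\xi)\in\mathcal C_1\text{ for }0\le j\le N\}$.*

1. *We have $|E_N|\ge20^{-N}$.*
2. *Let $\varepsilon(6\Lambda)^N\le1/(100\Lambda)$, $\delta\le\varepsilon/100$ and $\xi^N\in\Phi^N(E_N)$. Consider successive points $\xi^N,\dots,\xi^0,\tilde\xi^0,\dots,\tilde\xi^N$. Suppose that each of the relations*
$$|\xi^{j-1}-\Phi^{-1}(\xi^j)|\le\delta,\qquad|\tilde\xi^0-\xi^0-\varepsilon e_1|\le\varepsilon/4,\qquad|\tilde\xi^j-\Phi(\tilde\xi^{j-1})|\le\delta$$
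*holds whenever the earlier point lies in $\mathcal C_2$. Then all the points lie in $\mathcal C_2$, and $|\tilde\xi^N_1-\xi^N_1|\ge\varepsilon\Lambda^N/2$.*

*Proof.* (1) Call a curve admissible if it lies in $\mathcal C_1$ and is a $C^1$ graph over $[-1,1]$ with slope at most $1$. The interval $[-1/2,1/2]$ contains at least $\Lambda/4$ of the intervals $\{|\Lambda\xi_1-l\pi|\le\pi/4\}$, $l\in\mathbb Z$. Over each of them, the derivative of $\Phi_1$ along an admissible curve has modulus in $[2\Lambda,5\Lambda]$, and $\Phi_1$ crosses $[-1,1]$. The part that lands in $\mathcal C_1$ is mapped onto an admissible curve.

By iteration, each horizontal segment of $\mathcal C_1$ meets $E_N$ in length at least $2(\Lambda/4)^N(5\Lambda)^{-N}$. Fubini's theorem gives (1).

(2) Let $y^j=\Phi^{j-N}(\xi^N)\in\mathcal C_1$. The maps $\Phi^{\pm1}$ are $5\Lambda$-Lipschitz on $\mathcal C_3$, so
$$|\xi^j-y^j|\le\delta(6\Lambda)^N\le\frac1{100\Lambda},\qquad|\xi^j-\Phi(\xi^{j-1})|\le5\Lambda\delta.$$
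We show by induction that $z^j=\tilde\xi^j-\xi^j$ satisfies
$$|z^j_2|\le|z^j_1|,\qquad\varepsilon\Lambda^j/2\le|z^j_1|\le2\varepsilon(6\Lambda)^j.$$
This holds for $j=0$. If it holds for $j-1$, the segment $[\xi^{j-1},\tilde\xi^{j-1}]$ lies within $3/(100\Lambda)$ of $y^{j-1}$. Since $y^{j-1},y^j\in\mathcal C_1$, we have $|4\sin\Lambda y_1^{j-1}|\le2.01$. On the segment, therefore, $\partial_1\Phi_1$ has constant sign and modulus in $[3.3\Lambda,4.1\Lambda]$. The other entries of $D\Phi$ are at most $1.01$ in modulus.

Now $z^j$ differs from $\Phi(\tilde\xi^{j-1})-\Phi(\xi^{j-1})$ by at most $6\Lambda\delta\le0.12\Lambda|z_1^{j-1}|$. Hence
$$3\Lambda|z^{j-1}_1|\le|z^j_1|\le5\Lambda|z_1^{j-1}|,\qquad|z_2^j|\le\Lambda|z_1^{j-1}|,$$
which closes the induction. ∎

## 4. On stirring flows near a corner

### 4.1. Parameters

Fix a re-entrant vertex and an exponent $q>2$ such that
$$\beta:=1-\frac2q<\frac{4\nu^*}{6-2\lambda-(1-\lambda)\nu^*},\qquad\nu^*=\lambda^*-\lambda.$$
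If $\omega\le5\pi/4$, then $\nu^*=1-\lambda$ and this condition is exactly $q<q_*(\omega)$.

Choose $\nu\in(0,\nu^*)$ so that $\mu:=4\nu/(6-2\lambda-(1-\lambda)\nu)$ exceeds $\beta$. Direct computation gives
$$\frac{1+\lambda}{3-\lambda}\,\nu<\mu<\nu,\qquad2\mu=\nu\,\frac{4+(1-\lambda)\mu}{3-\lambda}.\tag{4.1}$$
Fix $\alpha\in(\lambda+\nu,\lambda^*)$, put $\gamma=(\alpha-\lambda-\nu)/10<1/20$, and choose an integer $n_*\ge1/\gamma$. For large $k$ set
$$\ell_k=n_*^k,\quad r_k=e^{-\ell_k},\quad\varrho_k=r_k^{3/2},\quad\eta_k=\ell_k^{-4},\quad\Lambda_k=\sqrt k,$$
$$K_k=r_k^{-\mu},\qquad S_k=r_k^{-\nu},\qquad L_k=r_k^{\lambda-1}/\eta_k,\qquad J_k=r_k^2\eta_k^2/K_k.$$
We often omit the index $k$. The notation $a\preceq b$ means $a\le C\ell^Cb$, with $C$ independent of $k$. Such factors are absorbed by any positive power of $r$.

The chart
$$\iota_k(\xi)=r\,\Gamma(\eta\xi_1,\ 1+\eta\xi_2/K)$$
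has Jacobian of modulus $J$, and in it $V=L\,\partial_{\xi_1}$.

### 4.2. The stirring field

Fix $\varphi_1,\dots,\varphi_5\in C_c^\infty(0,1)$, nonnegative, of integral one, with disjoint supports in this order. Let $W=\sum\varphi_i(s)W_i(x)$. A *run* of $W$ on $[t_0,t_0+l]$ is the field $l^{-1}W((t-t_0)/l)$. A *reverse run* is $-l^{-1}W(1-(t-t_0)/l)$.

Suppose that $AW_i=\mathbb PG_i$ and that $\bar u$ is a succession of such runs. We write $\bar g$ for the field obtained by replacing each $W_i$ by $G_i$, so that $A\bar u=\mathbb P\bar g$.

**Proposition 12.** *For large $k$ there are fields $W_i,G_i$ with $AW_i=\mathbb PG_i$, and a $\Lambda$-map $\Phi$, with the following properties.*

*(1) We have $W_2=-W_4=Sr^{1-\lambda}U$ and $W_1,W_3,W_5\in C_c^\infty(\Omega\cap B(r^{1/2}))$. For a fixed $c>0$,*
$$\|W_i\|_\infty+\|\nabla W_i\|_2+\|W_i\cdot\nabla W_i\|_\infty\preceq r^{10\gamma},\qquad\|G_i\|_q\preceq r^c.$$

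*(2) Let $\bar u$ consist of at most $2\ell$ runs and reverse runs, and vanish at other times. Then*
$$\int\sup_{|x|\ge\varrho_{k-1}/4}\Big(|\nabla\bar u|+\frac{|\bar u|}{|x|}\Big)dt\le r_{k-1}.\tag{4.2}$$
*Let also $\int\|Aw\|_2\,dt\le r^5$, and let $x(t)$ be an integral curve of $\bar u+w$.*

- *(a) If the curve starts in $\iota(\mathcal C_4)\cup B(\varrho_k)\cup\{\varrho_{k-1}\le|x|\le R_0\}$, then $\bar g(t,x(t))=0$ at all times.*
- *(b) If it starts in $\iota(\mathcal C_4)$, then between runs $\xi=\iota^{-1}(x)$ satisfies*
$$\dot\xi=L\big(\kappa(w)e_1+O(r^{10\gamma}\|Aw\|_2)\big).\tag{4.3}$$
*A run on an interval $I$ that starts at $\xi\in\mathcal C_3$ ends within $\ell^{1/2}L\int_I\|Aw\|_2$ of $\Phi(\xi)$. The same holds for a reverse run with $\Phi^{-1}$.*

*Proof.* The map $F_\Lambda$ is the result of three successive shears:
$$\xi_2\mapsto\xi_2+\xi_1-4\sin\Lambda\xi_1,\qquad\xi_1\mapsto\xi_1-\xi_2,\qquad\xi_2\mapsto\xi_2+\xi_1.\tag{4.4}$$
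In the variable $y=x/r$, we realize the first and third near $y_0=\Gamma(0,1)$, and the second near $y_S=\Gamma(S,1)$.

**Step 1. The fields.** In complex notation let $Z(y)=(y-y_0)/V(y_0)$. Put
$$\mathcal G_1(z)=\frac{z^2}2+\frac4\Lambda\cos\Lambda z,\qquad\mathcal G_5(z)=\frac{z^2}2,\qquad\mathbf n=\partial_P\Gamma(S,1),\qquad d_S=S^{\frac{1-\lambda}{3-\lambda}},$$
and define
$$\Psi_i=-\frac{\eta^2}K\operatorname{Re}\mathcal G_i(Z/\eta)\quad(i=1,5),\qquad\Psi_3=-\frac K2\Big(\frac{(y-y_S)\cdot\mathbf n}{|\mathbf n|^2}\Big)^2.$$
Take $\chi_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$\chi_1=\chi_5=\chi_0\Big(\frac{\operatorname{Re}Z}{60\ell\eta}\Big)\chi_0\Big(\frac{\operatorname{Im}Z}\eta\Big),\qquad\chi_3=\chi_0\Big(\frac{|y-y_S|}{c_1d_S}\Big).$$
For a small fixed $c_1$, all three cut-offs are supported in $\{1/2\le\psi\le2\}$. For odd $i$ let
$$W_i(x)=r\big(\nabla^\perp(\chi_i\Psi_i)\big)(x/r),\qquad G_i=-\Delta W_i,$$
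and let $G_2=-G_4=Sr^{1-\lambda}g_U$. Each $\Psi_i$ is harmonic or quadratic. Therefore $G_i$ vanishes wherever $\chi_i$ is locally equal to $1$.

Since $e^{C\Lambda}=\ell^{o(1)}$, scaling gives $\|G_1\|_q+\|G_5\|_q\preceq K^{-1}r^{-\beta}=r^{\mu-\beta}$. By Lemma 8 and (4.1),
$$\|G_3\|_q\lesssim KS^{-\frac4{3-\lambda}}(rd_S)^{-\beta}=r^{(\mu-\beta)\left(1-\nu\frac{1-\lambda}{3-\lambda}\right)}.$$
For odd $i$ we have $\|\nabla W_i\|_\infty\lesssim1$, and the support lies in $\{|x|\lesssim rS^{2/(3-\lambda)}\}$, where $rS^{2/(3-\lambda)}\le r^{3/5}$. Also $Sr^{1-\lambda}\le r^{10\gamma}$. This proves (1).

Only $W_2$ and $W_4$ contribute to (4.2). Their contribution is $\preceq r^{10\gamma}\varrho_{k-1}^{\lambda-1}\le r_{k-1}^9$.

**Step 2. The motion in the chart.** During a run use the moving coordinates
$$x=r\,\Gamma\Big(S\int_0^s(\varphi_2-\varphi_4)+\eta\xi_1,\ 1+\eta\xi_2/K\Big),\qquad\xi\in\mathcal C_{30\ell}.$$
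The fields $W_2$ and $W_4$ leave $\xi$ fixed. For $i=1,5$, Taylor's formula gives $Z/\eta=\xi_1+O(\ell^{-2})$ in $C^2(\mathcal C_{30\ell})$. For $i=3$, Lemma 8 and (4.1) give $|y-y_S|=o(d_S)$ and
$$\frac K\eta\,\frac{(y-y_S)\cdot\mathbf n}{|\mathbf n|^2}=\xi_2+O\big(\ell^2(K/S+1/K)\big)\quad\text{in }C^2(\mathcal C_{30\ell}).$$
In particular, the relevant cut-off equals $1$ near the moving box.

The field $W_i$ acts there by $\dot\xi=(K/\eta^2)(\partial_{\xi_2}\Psi_i,-\partial_{\xi_1}\Psi_i)$. This differs by $O(\ell^{-1})$ in $C^1$ from the field generating the corresponding shear in (4.4). Let $\Phi$ be the resulting time-one map. It preserves area. The Gronwall factors are $e^{C\Lambda}=\ell^{o(1)}$, so $\Phi$ is a $\Lambda$-map.

Now add $w$. Its part $\kappa(w)V$ contributes exactly $L\kappa(w)e_1$. By (2.5) and Lemma 8, the remainder, written in the variable $y$, has size
$$\lesssim r^{\alpha-1}\langle Q\rangle^{\frac{1-\lambda}{3-\lambda}}\|Aw\|_2.$$
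Up to sign, its $Q$- and $P$-components are its wedge products with $\partial_P\Gamma$ and $\partial_Q\Gamma$. They are bounded by $Cr^{\alpha-1}S\|Aw\|_2$ and $Cr^{\alpha-1}\|Aw\|_2$. Its contribution to $\dot\xi$ is thus
$$\lesssim Lr^{\alpha-\lambda}(S+K)\|Aw\|_2\lesssim Lr^{10\gamma}\|Aw\|_2.$$

This gives (b), by Gronwall's inequality, as long as $\xi$ remains in $\mathcal C_{30\ell}$. Since $|F_\Lambda^{\pm1}(\xi)|\le|\xi|+4$, each run together with the following pause increases $|\xi|$ by at most $5$. During a run, $|\xi|$ is at most twice its starting value plus $5$. So a curve starting in $\mathcal C_4$ never leaves $\mathcal C_{30\ell}$.

**Step 3. Proof of (a).** The total displacement of any curve is $o(1)$, so none of the curves in (a) reaches the support of $g_U$. A curve starting in $\iota(\mathcal C_4)$ avoids the other $G_i$ by Step 2. A curve starting in $\{|x|\ge\varrho_{k-1}\}$ stays outside $B(r^{1/2})$ by (4.2).

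Finally, a curve starting in $B(\varrho_k)$ has $\psi(x)\lesssim r^{3(1+\lambda)/2}$ initially. Until it meets the support of $W_1$, $W_3$ or $W_5$, only $w$ changes $\psi(x)$, and the change is $O(r^5)$. Those supports lie in $\{\psi\ge r^{1+\lambda}/2\}$, so they are never reached. ∎

## 5. On the passage from one scale to the next

### 5.1. The initial density and the force

Fix $0\le b\in C_c^\infty((-3,3)^2)$ with $b=3+\xi_1$ on $\mathcal C_2$. Let $\Pi(\xi)=\int_0^{10}b(\xi_1+s,\xi_2)\,ds$. Put
$$m_k=\lfloor\sqrt{\log k}\rfloor,\qquad a_k=r_k^{m_k},\qquad b_k=a_k\,b\circ\iota_k^{-1},\qquad\rho_0=1+\sum_{k\ge k_1}b_k.$$
On $\iota_k(\mathcal C_{13})$, the derivatives of $\iota_k^{-1}$ of order $j$ are $O(r_k^{-2j})$. Hence $\rho_0\in C^\infty(\overline\Omega)$, and $\rho_0\to1$ in $C^\infty$ as $k_1\to\infty$.

Fix $k_1$ so large that $\rho_0\le1+\varepsilon_0$ and, for $k\ge k_1$,
$$m_k\ge10,\qquad\iota_k(\mathcal C_{13})\subset\{r_k/2\le|x|\le2r_k\}\subset B(R_0/2).$$
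From now on constants may depend on $\rho_0$. Define
$$H_k=\frac{a_k^2}{\rho_0}\nabla(\Pi\circ\iota_k^{-1}),\qquad M_k=a_k^3L_kJ_k,\qquad\mathcal I_k(\rho)=\int(\rho-\rho_0)\,H_k\cdot V\,dx.$$
Then $M_k\ge a_k^3r_k^3$ for large $k$, and
$$\rho_0H_k\cdot V=a_k^2L_k\big(b(\cdot+10e_1)-b\big)\circ\iota_k^{-1},\qquad|H_k|\lesssim\frac{a_k^2K_k}{\eta_kr_k},\qquad|\operatorname{supp}H_k|\lesssim J_k.\tag{5.1}$$

Give $L^2_\sigma$ the inner product $(v,v')_0=\int\rho_0\,v\cdot v'$. Let $\mathcal A$ be the positive self-adjoint operator associated with the form $\int\nabla v:\nabla v'$. Then $D(\mathcal A)=D(A)$ with equivalent norms, and (2.1) holds for $\mathcal A$. By the Riesz theorem,
$$\kappa(v)=(\mathcal Av,\zeta)_0$$
for some $\zeta\in L^2_\sigma$. Since $\kappa(U)=1$, we have $\zeta\ne0$.

Put $\tau_k=1/\ell_k$, and call $I_k=(\tau_k,\tau_{k-1})$ *stage $k$*. Within stage $k$ write $\tau=\tau_k$ and $M=M_{k+1}$. A prime on a parameter means the index $k+1$.

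Fix $0\le\sigma\in C_c^\infty(1,2)$ of integral one, and let $\sigma_k(t)=\tau^{-1}\sigma(t/\tau)$. Define $v=v_k$ on $I_k$ by
$$\partial_tv+\mathcal Av=-r^\gamma M\dot\sigma_k\zeta,\qquad v(\tau)=0.$$
Then $\|v\|_{\mathbb E}\preceq r^\gamma M$. For $t\ge2\tau$, integration by parts gives
$$v(t)=r^\gamma M\int\sigma_k(s)\mathcal Ae^{-(t-s)\mathcal A}\zeta\,ds,\qquad\kappa(v(t))=r^\gamma M\int\sigma_k(s)\|\mathcal Ae^{-(t-s)\mathcal A/2}\zeta\|_0^2\,ds.$$
The last norm is at least $\|\mathcal Ae^{-\mathcal A/2}\zeta\|_0>0$. Therefore
$$\kappa(v(t))\gtrsim r^\gamma M,\qquad\|Av(t)\|_2\lesssim\tau^{-2}r^\gamma M\qquad(t\ge5\tau/2).\tag{5.2}$$

Set
$$\varepsilon=\varepsilon_k=L\int_{3\tau}^{4\tau}\kappa(v)\,dt\gtrsim\tau Lr^\gamma M.\tag{5.3}$$
Let $N=N_k$ be the largest integer with $\varepsilon(6\Lambda)^N\le1/(100\Lambda)$. We have $\varepsilon\le r$, $\log(1/\varepsilon)\lesssim m_{k+1}\ell$ and $m_{k+1}/\log\Lambda\to0$. Thus
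$$1\le N=o(\ell),\qquad\varepsilon\Lambda^N\ge\frac{6^{-N}}{600\Lambda^2}=r^{o(1)}.\tag{5.4}$$

Fix a large $k_0>k_1$. In each stage $k\ge k_0$, let $\bar u$ consist of

- $N$ reverse runs of equal length on $[3\tau-\tau^4,3\tau]$, and
- $N$ runs of equal length on $[4\tau,4\tau+\tau^4]$.

At all other times let $\bar u=0$. Then $\bar u(7\tau-t)=-\bar u(t)$ for $t\in[2\tau,5\tau]$, so each stage undoes its own stirring. For numbers $s_k\in[0,1]$ to be chosen, put
$$h=\sum_{k\ge k_0}s_k\sigma_k(t)H_{k+1},\qquad f=\partial_t\bar u+\bar u\cdot\nabla\bar u+\bar g+h.\tag{5.5}$$

In stage $k$, each time derivative costs only a power of $\ell$. Proposition 12(1) therefore shows that $f$ is $C^\infty$ in time with values in $L^q$, and that $\bar u\in\mathbb E$. It also shows that $f$ is smooth away from the vertex and tends to zero as $k_0\to\infty$. All of this is uniform in the $s_k$.

### 5.2. The induction

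**Proposition 13.** *Let $k_0$ be sufficiently large, and let $n\ge k_0$. There are $s_{k_0},\dots,s_n\in(0,1]$ and a solution $(\rho,w)$ of (2.6) on $(\tau_n,\tau_{k_0-1})$, with*
$$w(\tau_n)=0,\qquad\rho(\tau_n)=1+\sum_{j=k_1}^nb_j,$$
*such that for $k_0\le k\le n$:*

- *(a) $\|w\|_{\mathbb E(I_k)}\le a_{k+1}^2/r_{k+1}$;*
- *(b) $(\rho-1)\bar g=0$ in stage $k$;*
- *(c) $\mathcal I_{k+1}(\rho(\tau_k))\ge r_k^\gamma M_{k+1}$;*
- *(d) $\|\tilde b_k(\tau_{k-1})-b_k\|_2^2\ge4r_{k-1}^\gamma a_k^2J_k$.*

*Here $\tilde b_j(t)$ is $b_j$ transported by $u=\bar u+w$ from time $\tau_n$.*

*Proof.* Put $\tilde b_j=0$ for $j>n$. Then $\rho=1+\sum\tilde b_j$, and (d) holds for $k=n+1$. We argue by downward induction, with constants independent of $n$ and $k_0$. Suppose that the stages $j>k$ have been constructed.

**Step 1. Earlier stages leave the larger bumps in place.** Put $t^-=3\tau-\tau^4$. Consider any time $t_*\in[\tau,t^-]$ up to which the solution exists and satisfies (a). For now this means $t_*=\tau$. We have $\int_{\tau_n}^{t_*}\|Aw\|_2\,dt\lesssim a'$.

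By (4.2) for the stages $j>k$, an integral curve that meets $\{|x|\ge\varrho_k\}$ during $[\tau_n,t_*]$ changes its distance from $0$ by a factor of at most $2$. Compare it with the integral curve of $\bar u$ from the same starting point. The latter returns to that point after every stage. Gronwall's inequality gives
$$|x(t_*)-x(\tau_n)|\lesssim a'.\tag{5.6}$$
It also follows that particles from the bumps $j>k$ remain in $B(\varrho_k)$.

**Step 2. Proof of (c).** All functions in this step are taken at time $\tau$. On $\operatorname{supp}H_{k+1}$, Step 1 shows that $\tilde b_j=b_j=0$ for $j\le k$. The bumps $j\ge k+2$ contribute $O(a'^2)$ to $\rho-\rho_0$, and $\rho_0=1+O(a')$ there.

We have $\tilde b_{k+1}\ge0$, and $b$ and $b(\cdot+10e_1)$ have disjoint supports. So (5.1) gives
$$\mathcal I_{k+1}(\rho)\ge a'L'\int(b_{k+1}-\tilde b_{k+1})\,b_{k+1}\,dx-Ca'M.$$
Since $\|\tilde b_{k+1}\|_2\le\|b_{k+1}\|_2$, the integral is at least $\frac12\|b_{k+1}-\tilde b_{k+1}\|_2^2$. Now (d) for $k+1$ yields (c). We choose
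$$s_k=\frac{r^\gamma M}{\mathcal I_{k+1}(\rho(\tau))}\in(0,1].$$

**Step 3. Proof of (a) and (b).** We have $\|\nabla w(\tau)\|_2\le a'^4$ and, by (5.1), $\|h\|_{L^2(I_k;L^2)}\preceq a'^2K'^{1/2}$. Lemma 9 continues the solution through $I_k$ and gives (a).

Step 1 now applies with $t_*=t^-$. At that time, almost every particle with density different from $1$ lies in one of the three sets of Proposition 12(2a). This proves (b).

**Step 4. The velocity difference.** We claim that
$$\|A(w-v)\|_{L^2(2\tau,\tau_{k-1};L^2)}\le r^{2\gamma}M.\tag{5.7}$$
For $t\in[\tau,2\tau]$ define $Z(t)\in D(A)$ by
$$\int\nabla Z:\nabla\phi=s_k\int(\rho(t)-\rho_0)H_{k+1}\cdot\phi\qquad(\phi\in H^1_{0,\sigma}).$$
At time $\tau$ we have $|\rho-\rho_0|\lesssim a'$ on $\operatorname{supp}H_{k+1}$. For $\phi\in D(A)$, (2.5), (5.1) and the choice of $s_k$ give
$$(Z(\tau),\mathcal A\phi)_0=r^\gamma M\kappa(\phi)+O\big(MK'r'^{\,\alpha-\lambda}\|A\phi\|_2\big).$$
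Hence $\|Z(\tau)-r^\gamma M\zeta\|_2\lesssim r^{10\gamma}M$. On $[\tau,2\tau]$ we have $\partial_t\rho=-\operatorname{div}(\rho w)$, so
$$\|\partial_tZ\|_{H^1}\lesssim\|w\|_2\|H_{k+1}\|_{W^{1,\infty}}\lesssim a'^4r'^{-5}\le rM.$$
Thus $z=\sigma_kZ$, extended by zero, satisfies
$$\|\partial_tz-r^\gamma M\dot\sigma_k\zeta\|_{L^2L^2}\preceq r^{10\gamma}M.\tag{5.8}$$

Put $e=w-z-v$. Since $\rho_0h$ is a gradient, (2.6) gives
$$(\partial_te+\mathcal Ae,\phi)_0=-(\partial_tz-r^\gamma M\dot\sigma_k\zeta,\phi)_0+\int\big[(\rho_0-\rho)\partial_tw-\rho(w\cdot\nabla w+\bar u\cdot\nabla w+w\cdot\nabla\bar u)\big]\cdot\phi.$$
Because $\rho_0$ is Lipschitz,
$$\|\rho-\rho_0\|_\infty\lesssim a_{n+1}+\int_{\tau_n}^{\tau_{k-1}}\|u\|_\infty\,dt\preceq r^{10\gamma}.$$
Also $\|\bar u\|_\infty+\|\nabla\bar u\|_2\preceq r^{10\gamma}$, and $z=0$ whenever $\bar u\ne0$. The terms containing $\rho_0-\rho$ or $\bar u$ are therefore $\preceq r^{10\gamma}(M+\|e\|_{\mathbb E})$ in $L^2L^2$. Finally,
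$$\|w\cdot\nabla w\|_{L^2L^2}+\|\nabla e(\tau)\|_2\lesssim a'^4r'^{-2}\le rM.$$
By (2.1) for $\mathcal A$ and (5.8), $\|e\|_{\mathbb E}\preceq r^{10\gamma}(M+\|e\|_{\mathbb E})$. Absorbing the last term proves (5.7).

**Step 5. Proof of (d).** Consider a particle that lies in $\iota(\Phi^N(E_N))$ at time $t^-$. Record its coordinate $\xi$ at time $t^-$, after each reverse run, after the pause $[3\tau,4\tau]$, and after each run.

By Proposition 12(2b), (5.2), (5.3) and (5.7), the error in each run is at most
$$C\ell^{1/2}L\big(\tau^2r^\gamma M+r^{2\gamma}M\big)=o(\varepsilon).$$
By (4.3) and the same estimates, the displacement during the pause is $\varepsilon e_1+o(\varepsilon)$. Proposition 11(2) applies. The particle ends in $\iota(\mathcal C_2)$, and its first coordinate has changed by at least $\varepsilon\Lambda^N/2$.

Its net displacement before $t^-$ is $O(a')$ by (5.6). The same holds on $[4\tau+\tau^4,\tau_{k-1}]$ by (a). Since $b=3+\xi_1$ on $\mathcal C_2$ and $\|\nabla b_k\|_\infty\lesssim a_kr^{-2}$, (5.4) gives
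$$|b_k(x(\tau_{k-1}))-b_k(x(\tau_n))|\ge a_k\varepsilon\Lambda^N/4.$$
These particles have total measure $J|E_N|$. By Proposition 11(1) and (5.4),
$$\|\tilde b_k(\tau_{k-1})-b_k\|_2^2\ge a_k^2J\,20^{-N}(\varepsilon\Lambda^N/4)^2\ge a_k^2J\,r^{o(1)}.$$
As $r_{k-1}^\gamma=r^{\gamma/n_*}$, this proves (d) for large $k$. ∎

## 6. Two solutions with the same data, a proof of Theorem 1

Take $k_0$ so large that Proposition 13 applies and $\tau_{k_0-1}<T$. Let $(\rho^n,w^n)$ and $s_k^n$ be given by that proposition, and put $s_k^n=0$ for $k>n$. Extend the solution by its initial value on $[0,\tau_n]$, replacing $\bar u$ by zero there. Continue it to time $T$ by Lemma 9.

By (a), the sequence $w^n$ is bounded in $\mathbb E(0,T)$. Along a diagonal subsequence,

- $s_k^n\to s_k$ for every $k$;
- $w^n\to w$ weakly in $\mathbb E(0,T)$ and strongly in $L^2H^1$;
- $\rho^n\to\rho$ in $C([0,T];L^2)$.

Define $h$ and $f$ by (5.5) with these $s_k$. The limit solves (2.6) with data $(\rho_0,0)$, and it inherits (b) and (c). By (b), $A\bar u=\mathbb P(\rho\bar g)$. Adding this identity to (2.6) shows that $(\rho,\bar u+w)$ is a strong solution of (1.1).

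For the second solution, let $\bar\rho$ in each stage be $\rho_0$ transported by $\bar u$, and let $\bar\rho=\rho_0$ after the last stage. By the time symmetry of $\bar u$ and uniqueness for the transport equation, $\bar\rho=\rho_0$ outside the intervals $[3\tau_k-\tau_k^4,4\tau_k+\tau_k^4]$. Also $\|\bar\rho(t)-\rho_0\|_\infty\to0$ as $t\to0$. So $\bar\rho$ solves the transport equation on $(0,T)$ with datum $\rho_0$.

Proposition 12(2a) with $w=0$ gives $\bar\rho\bar g=\bar g$. Moreover $\bar\rho h=\rho_0h$ is a gradient. Hence $(\bar\rho,\bar u)$ is a strong solution with the same data and the same force.

For every $k\ge k_0$,
$$\mathcal I_{k+1}(\rho(\tau_k))\ge r_k^\gamma M_{k+1}>0=\mathcal I_{k+1}(\bar\rho(\tau_k)).$$
Thus the densities differ at the times $\tau_k\to0$. By uniqueness for the transport equation, the velocities differ on every interval $(0,t)$. ∎

## 7. On the Lagrangian flow near a corner, a proof of Theorem 3

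Lemma 6 gives $\lambda>2/3$ at every re-entrant vertex. Hence $1-2/q_*<3/10$, and we may assume $q\le3$. Let $(\rho,u)$ be any strong solution. We first prove that
$$\rho\in L^\infty(0,T;W^{1,3}(\Omega)).\tag{7.1}$$

**Step 1. The density is continuous.** Apply Proposition 7 with $p=2$. Away from the re-entrant vertices, $u\in L^2H^2$. So $u$ is log-Lipschitz there, with a constant that is integrable in time. Near a re-entrant vertex the same holds for $u-\kappa(u)V$, which vanishes on the walls.

By (2.3) and $\psi\lesssim d^{1+\lambda}$, an integral curve near that vertex satisfies
$$\Big|\frac{d}{dt}\psi(x(t))\Big|\lesssim\|Au\|_2\,\psi\,(1+|\log\psi|).$$
It can therefore neither reach nor leave the vertex. All integral curves in $\overline\Omega$ are unique, so the flow $X$ and its inverse are continuous. Thus $\rho\in C([0,T]\times\overline\Omega)$.

**Step 2. We have $\partial_tu\in L^2L^q$.** In a bounded planar Lipschitz domain and for $2\le q\le4$, the projection $\mathbb P$ is bounded on $L^q$, the Stokes operator has maximal $L^2(L^q)$ regularity, and
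$$\|e^{-tA}\|_{L^2\to L^q}\lesssim t^{-(1/2-1/q)}.$$
See [12, Section 1].

Write $u=\nabla^\perp\Upsilon$. Take a finite smooth partition of unity $\{\phi_j\}$ on $[0,T]\times\overline\Omega$, so fine that each support meets at most one boundary component. Normalize $\Upsilon$ to vanish on that component, and set $u_j=\nabla^\perp(\phi_j\Upsilon)$. Then $u_j(0)\in D(A)$, and
$$\rho\,\partial_tu_j-\Delta u_j+\nabla(\phi_j\pi)=F_j.$$
Here $F_j$ is the sum of $\phi_j\rho(f-u\cdot\nabla u)$ and terms linear in $\Upsilon,\partial_t\Upsilon,u,\nabla u,\pi$ with bounded coefficients. By Proposition 7 with $p=4/3$ and Sobolev embedding, $F_j\in L^2L^q$.

By Step 1, we may arrange that $\rho$ is as close as we wish to a constant $c_j\in[\min\rho_0,\max\rho_0]$ on $\operatorname{supp}\phi_j$. Write
$$c_j\partial_tu_j+Au_j=\mathbb P\big(F_j+(c_j-\rho)\mathbf 1_{\operatorname{supp}\phi_j}\partial_tu_j\big).$$
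This makes $\partial_tu_j$ the fixed point of a map that is a contraction in both $L^2L^2$ and $L^2L^q$. The initial value contributes a term in $L^2L^q$, by the smoothing estimate. This proves the claim.

Consequently $\mathcal N(t)=\|\rho(f-\partial_tu-u\cdot\nabla u)\|_q$ belongs to $L^2(0,T)$. By Proposition 7 and Lemma 6, $|\nabla u|\lesssim\mathcal N$ away from the re-entrant vertices. Near such a vertex, taking $p=q_*$ gives
$$u=\kappa(t)V+w,\qquad|\kappa|+\|w\|_{C^{1,\beta}}\lesssim\mathcal N,\qquad\beta=\frac{4(1-\lambda)}{5-\lambda^2}.$$
Note that $(1-\lambda)/(2-\lambda)\le\beta\le1-\lambda$.

**Step 3. Commutators.** The field $w$ vanishes on two non-parallel walls, so $\nabla w(0)=0$. Comparison with the nearest boundary point gives
$$|\nabla w|\lesssim\mathcal NR^\beta,\qquad|w|\lesssim\mathcal NdR^\beta,\qquad|\partial_Rw|\lesssim\mathcal Nd^\beta.$$
Integrating $\partial_\theta w_\theta=-\partial_R(Rw_R)$ from the wall gives $|w_\theta|\lesssim\mathcal Nd^{1+\beta}$.

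In the coordinates of Lemma 8 let
$$Y=P\partial_P=\frac{x-(1-\lambda)QV}{1+\lambda}.$$
Then $[V,Y]=0$ and $|V\wedge Y|=\psi\approx d|V|$. By Lemma 8 and homogeneity, $|Q|\lesssim R/|V|$. Thus $|Y|\lesssim R$ and $|Y_\theta|\lesssim d$.

Expanding in radial and angular components and using (2.3), we obtain
$$|[w,V]|\lesssim\mathcal N|V|d^\beta,\qquad|[w,x]|\lesssim\mathcal NRd^\beta,\qquad|w\cdot\nabla Q|=\frac{|w\wedge Y|}{\psi}\lesssim\frac{\mathcal NRd^\beta}{|V|}.$$
It follows that $|[w,Y]|\lesssim\mathcal NRd^\beta$.

Let $y=y_1V+y_2Y$ be a tangent vector carried by the flow. The singular part of $u$ commutes with both $V$ and $Y$, so
$$\dot y_1V+\dot y_2Y=-y_1[w,V]-y_2[w,Y].$$
Taking wedge products with $Y$ and $V$ yields
$$|\dot y_1|\lesssim\mathcal N\Big(Rd^{\beta-1}|y_1|+\frac{R^2d^\beta}{\psi}|y_2|\Big),\qquad|\dot y_2|\lesssim\mathcal N\big(R^{\lambda-1}d^\beta|y_1|+Rd^{\beta-1}|y_2|\big).\tag{7.2}$$

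**Step 4. The derivative of the flow.** Consider an interior trajectory that at some time comes within a small distance $\epsilon$ of the vertex. Let $P$ be the value of $\psi$ at that time. Near the vertex, $|\dot\psi|\lesssim\mathcal N\psi$ and $|u|\lesssim\mathcal N|V|$. Hence
$$\psi\approx P,\qquad d\approx(PR^{1-\lambda})^{1/2},\qquad\Big|\frac d{dt}R^{(3-\lambda)/2}\Big|\lesssim\mathcal NP^{1/2}.$$
For small $\epsilon$, the trajectory therefore stays close to the vertex on all of $[0,T]$, and $R^{(3-\lambda)/2}P^{-1/2}$ varies by at most a constant. There are two cases.

*Case 1: $R\ge P^{1/(3-\lambda)}$ at all times.* Then $R$ is comparable to a constant $R_1$, and $d\lesssim R^{2-\lambda}$. The trajectory stays near one wall. Use Cartesian coordinates with $x_2=d$ the distance to that wall. Then $\psi/x_2^2$ is smooth and homogeneous of degree $\lambda-1$ there, and $|\partial_1w|\lesssim\mathcal Nd^\beta\lesssim\mathcal NR^{1-\lambda}$. So
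$$|\partial_1u_1|+|\partial_2u_2|\lesssim\mathcal N,\qquad|\partial_2u_1|\lesssim\mathcal NR_1^{\lambda-1},\qquad|\partial_1u_2|\lesssim\mathcal NR_1^{1-\lambda}.$$
By Gronwall's inequality, $|y\cdot e_1|+R_1^{\lambda-1}|y\cdot e_2|$ changes by a bounded factor. Thus $|y|$ changes by a factor $\lesssim R^{\lambda-1}\le R^{-1/2}$.

*Case 2: otherwise.* Then $P^{1/(1+\lambda)}\lesssim R\lesssim P^{1/(3-\lambda)}$ and $d\gtrsim R^{2-\lambda}$ at all times. The coefficients in (7.2) satisfy
$$Rd^{\beta-1}\lesssim1,\qquad R^{\lambda-1}d^\beta\lesssim P^{-\frac{1-\lambda-\beta}{1+\lambda}},\qquad\frac{R^2d^\beta}\psi\lesssim P^{\frac{\lambda-1+\beta(2-\lambda)}{3-\lambda}}.$$
For our value of $\beta$ the two exponents cancel:
$$\frac{1-\lambda-\beta}{1+\lambda}=\frac{\lambda-1+\beta(2-\lambda)}{3-\lambda}=\frac{(1-\lambda)^2}{5-\lambda^2}=:\vartheta.$$
Therefore $|y_1|+P^\vartheta|y_2|$ changes by a bounded factor.

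Since $\lambda>2/3$, we have $\vartheta\le1/36$ and $|V|+RP^{-\vartheta}\lesssim P^{2/5}$. Consequently
$$|y|\lesssim P^{2/5}\big(|y_1|+P^\vartheta|y_2|\big),\qquad|y_1|+P^\vartheta|y_2|\lesssim P^{-3/5}|y|.$$
So $|y|$ changes by a factor $\lesssim P^{-1/5}\lesssim R^{-(3-\lambda)/5}\le R^{-1/2}$.

In both cases the bound holds between any two times, with $R$ evaluated at either one. Along trajectories that stay at distance at least $\epsilon$ from all re-entrant vertices, the derivative of the flow is bounded. Since $\rho(t)=\rho_0\circ X(t)^{-1}$, it follows that $|\nabla\rho|\lesssim R^{-1/2}$ near each re-entrant vertex, and that $\nabla\rho$ is bounded elsewhere. This proves (7.1).

**Step 5. Comparison of two solutions.** Let $(\rho^1,u^1)$ and $(\rho^2,u^2)$ be strong solutions with the same data. Put $\hat\rho=\rho^1-\rho^2$ and $\hat u=u^1-u^2$. By Step 2,
$$F=f-\partial_tu^2-u^2\cdot\nabla u^2\in L^2L^q.$$
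The transport equations and (7.1) give
$$\frac d{dt}\|\hat\rho\|_2^2\le2\|\hat\rho\|_2\|\hat u\|_6\|\nabla\rho^2\|_3\lesssim\|\hat\rho\|_2\|\nabla\hat u\|_2.$$
The momentum equations give
$$\frac12\frac d{dt}\int\rho^1|\hat u|^2+\|\nabla\hat u\|_2^2\lesssim\|\nabla u^2\|_2\|\hat u\|_4^2+\|F\|_q\|\hat\rho\|_2\|\hat u\|_{2q/(q-2)}.$$
By the inequalities of Ladyzhenskaya, Sobolev and Young, $\mathcal E=\|\hat\rho\|_2^2+\int\rho^1|\hat u|^2$ satisfies
$$\dot{\mathcal E}\lesssim\big(1+\|\nabla u^2\|_2^2+\|F\|_q^2\big)\mathcal E.$$
The coefficient is integrable and $\mathcal E(0)=0$, so $\mathcal E\equiv0$. ∎
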